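# The no-slip condition at a rough surface, starting from specular reflection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hard-sphere Boltzmann equation in a channel whose rough walls reflect molecules specularly. Let $\varepsilon$ be the Knudsen number, $\delta$ the wavelength of the roughness and $\sigma$ its slope. If $\sigma^2\gg\delta+\varepsilon$, renormalized solutions converge to Leray solutions of the incompressible Navier–Stokes–Fourier system with the no-slip condition at an insulated wall. The ratio $\delta/\varepsilon$ is arbitrary, the roughness need not be periodic or ergodic, and the limit flow may be large. The threshold is sharp: if $\sigma^2\ll\delta+\varepsilon$, the limit slips perfectly. For $\delta=\sigma^2=\varepsilon$ we obtain a Navier condition, with an explicit friction matrix.

*Keywords:* wall laws, rough boundaries, Boltzmann equation, specular reflection, hydrodynamic limit.

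## 1. Introduction

Why does a viscous fluid stick to a wall? One classical answer, developed by Richardson [20], is that walls are rough. A fluid that cannot cross a wall with many different normals is brought to rest there, even if it slides freely over each asperity.

This was made rigorous in [6, 5]. For a wall of wavelength $\delta$, the critical amplitude $\delta^{3/2}$ was found in [7]. Dalibard and Gérard-Varet [9] proved error estimates and a Navier wall law for small steady planar flows. They proposed to read the roughness effect as a justification of the no-slip condition that does not depend on the microscopic mechanism. Wall laws starting from no-slip have since been extended to very irregular three-dimensional boundaries [13, 12].

All these works assume that the fluid equations hold inside the asperities. They say nothing about roughness at or below the mean free path, and they start from a fluid boundary condition rather than from a law for the molecules.

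Kinetic theory offers a second answer. In Maxwell's model [17], a fraction $\alpha$ of the molecules is re-emitted diffusely and the rest is reflected specularly. In the hydrodynamic limit, the no-slip condition appears when $\alpha$ is much larger than the Knudsen number. This was proved by Masmoudi and Saint-Raymond [16] in the Stokes regime, and in [21, 14] in the Navier–Stokes regime. The friction is then put in by hand, through the diffuse part, and $\alpha=0$ gives perfect slip. Scattering laws have been derived from roughness in collisionless or formal settings [1, 4]. We know of no earlier derivation of the no-slip condition from specular reflection.

This article gives such a derivation, and determines how rough the wall has to be. Write $x=(x_h,x_3)$, $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, and
$$\Omega=\mathbb T^2\times(0,1),\qquad \Omega^\varepsilon=\{h(x_h)<x_3<1-h(x_h)\}.$$
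The profile $h=h^\varepsilon$ is smooth, $\|h\|_\infty\to0$ as $\varepsilon\to0$, and $K:=\|\nabla h\|_\infty\le K_0$. The walls are mirror images only to save notation; the flow has no symmetry. We denote by $\Gamma$ the lower wall, by $n$ the inward unit normal, and by $\Lambda_s$ the layer $\{0<d(x)<s\}$, where $d(x)=x_3-h(x_h)$.

The density of the gas is $MG(t,x,v)$, with $M=(2\pi)^{-3/2}e^{-|v|^2/2}$. It obeys
$$
\begin{cases}
\varepsilon\partial_tG+v\cdot\nabla_xG=\dfrac1\varepsilon\displaystyle\iint(G'G'_*-GG_*)\,|v-v_*|M_*\,dv_*\,de,& x\in\Omega^\varepsilon,\\[2mm]
G(t,x,v)=G(t,x,v-2(v\cdot n)n),& x\in\partial\Omega^\varepsilon.
\end{cases}\tag{B$^\varepsilon$}
$$
Here $e\in\mathbb S^2$ and $v',v'_*=\frac12(v+v_*\pm|v-v_*|e)$. Brackets $\langle\cdot\rangle$ denote integration against $M\,dv$, and $\langle\!\langle\cdot\rangle\!\rangle$ integration against $d\mu=|v-v_*|MM_*\,dv\,dv_*\,de$.

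A *renormalized solution* is a nonnegative $G\in C([0,\infty);L^1(Mdvdx))$ with the following two properties. For each $C^1$ function $f$ with compactly supported derivative, $f(G)$ satisfies the equation obtained by the chain rule, and its trace satisfies the reflection law. Moreover, with $H(z)=z\log z-z+1$,
$$
\int\langle H(G(t))\rangle+\frac1{4\varepsilon^2}\int_0^t\!\!\int\Big\langle\!\!\Big\langle(G'G'_*-GG_*)\log\frac{G'G'_*}{GG_*}\Big\rangle\!\!\Big\rangle\le\int\langle H(G(0))\rangle .\tag{1.1}
$$
Such solutions exist for all data of finite entropy; see [11] and the accounts in [18, 14]. Periodicity in $x_h$ plays no role in that theory. We consider **any** family of renormalized solutions with
$$\int\langle H(G^\varepsilon(0))\rangle\le C_0\varepsilon^2,$$
where $C_0$ is arbitrary. Fluctuations are extended by zero outside $\Omega^\varepsilon$.

Let $\Sigma f=f'+f'_*-f-f_*$, and let $Lf=-\iint\Sigma f\,|v-v_*|M_*\,dv_*de$ be the linearized collision operator. Its kernel is spanned by the components of $b=(1,v,\frac12(|v|^2-3))$. Set
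$$A=v\otimes v-\tfrac13|v|^2I,\qquad B=\tfrac12(|v|^2-5)v,\qquad \hat A=L^{-1}A,\qquad \hat B=L^{-1}B,$$
and $\nu=\frac1{10}\langle\hat A:A\rangle$, $\kappa=\frac2{15}\langle\hat B\cdot B\rangle$.

We say that the gas *obeys a given wall law* if every sequence $\varepsilon\to0$ has a subsequence with the following properties.

- The fluctuation $(G^\varepsilon-1)/\varepsilon$ converges weakly in $L^1(Mdvdxdt)$, on bounded time intervals, to $(\rho,u,\theta)\cdot b$, with $\nabla(\rho+\theta)=0$. Its initial value converges weakly to some $g^{in}$.
- The fields $u$ and $\vartheta=\frac15(3\theta-2\rho)$ belong to $L^\infty_tL^2\cap L^2_{t,loc}H^1$. Together with the given wall law, they solve weakly
$$
\begin{cases}\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \operatorname{div}u=0,\quad \partial_t\vartheta+u\cdot\nabla\vartheta=\kappa\Delta\vartheta&\text{in }\Omega,\\ u_3=0,\quad\partial_3\vartheta=0&\text{on }\partial\Omega.\end{cases}\tag{NSF}
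$$
The initial data are the Leray projection of $\langle vg^{in}\rangle$, and $\langle(\frac15|v|^2-1)g^{in}\rangle$.
- For almost every $t$, with $D(u)$ the symmetric gradient,
$$
\int\big(\tfrac12|u|^2+\tfrac54\vartheta^2\big)(t)+\int_0^t\!\!\int\big(2\nu|D(u)|^2+\tfrac52\kappa|\nabla\vartheta|^2\big)\le\liminf\varepsilon^{-2}\!\int\langle H(G^\varepsilon(0))\rangle.\tag{1.2}
$$

The roughness is measured by two positive parameters $\delta$ and $\sigma$, which depend on $\varepsilon$. Let $E=\{K|\nabla h|\le1/4\}$. This is the whole wall when $K\le1/2$. Our non-degeneracy assumption is:

**(H)** *For every square $Q$ of side $\delta$ and every $\xi\in\mathbb R^3$,* $\quad\displaystyle\delta^{-2}\int_{Q\cap E}|\xi\cdot n|\,dx_h\ge\sigma|\xi|$.

**Theorem 1.** *Assume (H) and $\sigma^2/(\delta+\varepsilon)\to\infty$. Then the gas obeys the no-slip law $u|_{\partial\Omega}=0$. Moreover, for $t\le T$ and $\varepsilon\le s\le1/4$,*
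$$
\frac1s\int_{\Lambda_s}\Big|\int_0^t\frac{\langle vG^\varepsilon\rangle}\varepsilon\,dt'\Big|\,dx\le C_T\Big(\sqrt s+\frac\varepsilon s+\frac{\sqrt{\delta+\varepsilon}}\sigma\Big).\tag{1.3}
$$

The converse uses the matching upper bounds:

**(H′)** $\ |h|\le C\sigma\delta,\quad|\nabla h|\le C\sigma,\quad|\nabla^2h|\le C\sigma/\delta$.

**Theorem 2.** *Assume (H′), $\delta\to0$ and $\sigma^2/(\delta+\varepsilon)\to0$. Then the gas obeys the perfect slip law $\partial_3u_h|_{\partial\Omega}=0$.*

A generic periodic profile satisfies both assumptions with comparable $\sigma$ (Lemma 4). The critical amplitude is therefore $\delta\sqrt{\delta+\varepsilon}$. For $\delta\gg\varepsilon$ this is the continuum threshold of [7]. For $\delta\ll\varepsilon$, the squared slope plays the part of Maxwell's coefficient $\alpha$. The two regimes meet at $\delta=\varepsilon$, where we identify the critical law.

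**Theorem 3.** *Let $\omega(y)=\sum_{k\ne0}\omega_ke^{ik\cdot y}$ be a real trigonometric polynomial and $h=\varepsilon^{3/2}\omega(x_h/\varepsilon)$. Let $\varepsilon\to0$ through values for which all the frequencies $k/\varepsilon$ lie in $2\pi\mathbb Z^2$. Then the gas obeys the Navier law*
$$\nu\,\partial_nu_h=\mathbf A u_h\ \text{ on }\partial\Omega,\qquad \mathbf A=\sum_k\gamma(k)|\omega_k|^2\,k\otimes k,$$
*where $\partial_n$ is the inward normal derivative and*
$$\gamma(k)=\frac1\pi\int_{\mathbb R}\Big\langle v_3^2\,\big(ik\cdot v_h+i\ell v_3+L\big)^{-1}v_3^2\Big\rangle\,d\ell\ \in(0,\infty).$$

In all three cases the wall remains insulating. This differs from Maxwell's model, where no-slip comes with a prescribed wall temperature. We do not identify the critical law when $\delta/\varepsilon$ tends to $0$ or $\infty$.

The main difficulty is that (1.1) contains no boundary dissipation, whereas [16, 21, 14] obtain the no-slip condition from that term. We replace it by two estimates. First, the whole distribution is controlled, pointwise in $(t,x)$, by the dissipation and by its values on a single ball of velocities. We choose velocities that leave the wall in a straight line. Second, a kinetic trace theorem shows that the time-averaged distribution at the wall is within $\sqrt\varepsilon$ of a local equilibrium.

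The passage to the limit in the interior follows Bardos–Golse–Levermore [3], Golse–Saint-Raymond [10] and Lions–Masmoudi [15]. We prove it again, because we need it up to a wall that depends on $\varepsilon$.

Section 2 discusses (H). Section 3 contains the kinetic estimates and Section 4 the trace theorem. Theorem 1 is proved in Section 5, and Theorems 2 and 3 in Section 6.

## 2. The non-degeneracy assumption

Assumption (H) asks that the normals span $\mathbb R^3$ uniformly at scale $\delta$. It is a three-dimensional counterpart of the sufficient condition for a Poincaré inequality in [9, Section 2].

**Lemma 4.** *Let $\omega$ be smooth and $\mathbb Z^2$-periodic, $1/\delta\in\mathbb N$, and $h=s\delta\,\omega(x_h/\delta)$. Then (H′) holds with $\sigma=s$. Moreover (H) holds with $\sigma=cs$, $c>0$, in each of two cases:*

*(i) $\omega$ is not invariant in any direction, and $s$ is small;*

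*(ii) $\omega$ has a non-degenerate critical point, and $s$ is bounded.*

*Proof.* The first claim is clear. In case (i), take $\mathcal O=\mathbb T^2$. In case (ii), take for $\mathcal O$ a small fixed neighbourhood of the critical point. In both cases $E$ contains the rescaled copies of $\mathcal O$, and $1,\partial_1\omega,\partial_2\omega$ are linearly independent on $\mathcal O$. Hence $\int_{\mathcal O}|\xi_3-s\,\xi_h\cdot\nabla\omega|\gtrsim|\xi_3|+s|\xi_h|$. ∎

In particular, a profile of type (ii) with fixed slope gives the no-slip condition however fast $\delta$ tends to zero.

We shall use two geometric facts about the cone $\mathcal C=\{|v_3|>2K|v_h|\}$.

- **(R1)** If $v\in\mathcal C$ and $v_3>0$, then $d$ increases along $x+sv$ at a rate in $[v_3/2,3v_3/2]$. The map $(a,s)\mapsto(a,h(a))+sv$ is a bijection from $\mathbb T^2\times(0,\infty)$ onto $\{d>0\}$, with Jacobian in the same interval. If $v_3<0$, we use $-v$.
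- **(R2)** On $E$ we have $2K|n_h|\le n_3/2$. So the balls of centres $\pm n$ and radius $r_1$ lie in $\mathcal C\cap\{|v_3|\ge r_1\}$, for some $r_1\in(0,1/2)$ depending only on $K_0$. Specular reflection exchanges these two balls.

We fix a small closed ball $\mathsf B$, centred at $(0,0,1)$, inside $\{v_3>2K_0|v_h|,\ v_3>1/2\}$. We also fix $\zeta\in C_c^\infty(\mathsf B;\mathbb R^5)$ with $\int\zeta\otimes b\,dv=I$. For a field $U$ with values in $\mathbb R^5$, set
$$\mathcal A_sU(x)=\int\zeta(v)\,\big(b(v)\cdot U(x+sv)\big)\,dv.$$
This is a convolution with a smooth kernel at scale $s$, and it preserves constants. All arguments are written near the lower wall; the upper wall is treated in the same way.

## 3. Estimates up to the wall

We fix $T$ and take $\varepsilon$ small. Implicit constants may depend on $T$, $K_0$, $C_0$ and on the exponent $k$ of a weight. Unless specified, $\iint$ denotes integration over $(0,T)\times\Omega^\varepsilon$. We put
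$$w=1+|v|,\quad \|f\|^2=\langle |f|^2\rangle,\quad \|f\|_w^2=\langle w|f|^2\rangle,\quad \mathcal T=\varepsilon\partial_t+v\cdot\nabla_x,\quad R=|\log\varepsilon|,\quad 1_R=1_{|v|\le R}.$$

We use the following classical facts [8, Chapter 7], [2]. One has $L=\lambda(v)-\mathcal K$, where $\lambda\asymp w$ and $\mathcal K$ is compact on $L^2(M)$. The operator $L$ is self-adjoint, with domain $\{wf\in L^2(M)\}$. If $\Pi$ is the orthogonal projection onto its kernel, then
$$\langle fLf\rangle=\tfrac14\langle\!\langle(\Sigma f)^2\rangle\!\rangle\gtrsim\|f-\Pi f\|_w^2.$$

### 3.1. Renormalized fluctuations

Let $\beta$ be smooth and odd, with $0\le\beta'\le1$, $\beta(y)=y$ for $|y|\le1/2$, and $\beta'=0$ for $|y|\ge1$. Define
$$\varphi=\frac{2(\sqrt G-1)}\varepsilon,\qquad g=\frac{\beta(G-1)}\varepsilon,\qquad q=\frac{2(\sqrt{G'G'_*}-\sqrt{GG_*})}{\varepsilon^2},$$
$$J=\langle\!\langle q^2\rangle\!\rangle^{1/2},\qquad m=\min(\|\varphi\|,1/\varepsilon),\qquad S=J^2+\|\varphi\|_w^2.$$
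Since $H(z)\ge(\sqrt z-1)^2$ and $(y-z)\log(y/z)\ge4(\sqrt y-\sqrt z)^2$, inequality (1.1) gives
$$\sup_t\int\|\varphi\|^2\,dx+\iint J^2\lesssim1.\tag{3.1}$$
The definitions give
$$\varepsilon q=\Sigma\varphi+\tfrac\varepsilon2(\varphi'\varphi'_*-\varphi\varphi_*),\tag{3.2}$$
$$|g|\asymp\min(|\varphi|,1/\varepsilon),\qquad|g-y|\lesssim|\varphi-y|+\varepsilon y^2\quad\text{for all }y\in\mathbb R.\tag{3.3}$$
Outside the set $\mathcal X=\{\varepsilon|\varphi|>1/4\}$, we have $g=\varphi+\varepsilon\varphi^2/4$ and $\beta'(G-1)=1$.

The renormalized equation reads
$$\mathcal Tg=\beta'(G-1)\iint\big(q\sqrt{GG_*}+\tfrac14\varepsilon^2q^2\big)|v-v_*|M_*\,dv_*de.\tag{3.4}$$
The factor $\beta'(G-1)\sqrt G$ is bounded and equals $1+O(\varepsilon|\varphi|)$, while $\sqrt{G_*}=1+\varepsilon\varphi_*/2$. So the Cauchy–Schwarz inequality gives, for bounded $\psi$,
$$\langle w^k1_R|\mathcal Tg|\rangle\lesssim J+\varepsilon S,\qquad\langle|g\mathcal Tg|\rangle\lesssim S,\qquad|\langle\psi\mathcal Tg\rangle-\langle\!\langle\psi q\rangle\!\rangle|\lesssim\varepsilon S\|\psi\|_\infty.\tag{3.5}$$

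Let $\mathcal B=\{(t,x):t<T,\ \varepsilon\|\varphi\|>\eta_0\}$, where $\eta_0$ is a small constant. Then $|\mathcal B|\lesssim\varepsilon^2$. We have $m=\|\varphi\|$ outside $\mathcal B$, and $m\asymp1/\varepsilon$ on $\mathcal B$.

**Lemma 5.** *The following bounds hold, the last one for every $\eta>0$:*
$$\|\varphi-\Pi\varphi\|_w+\|g-\Pi\varphi\|\lesssim\varepsilon J+\varepsilon m^2\quad\text{outside }\mathcal B,\tag{3.6}$$
$$\|g-\Pi g\|\lesssim\varepsilon J+\varepsilon m^2,\qquad\langle w^kg^2\rangle\lesssim J+m^2\quad\text{everywhere},\tag{3.7}$$
$$\iint_{\mathcal B}\|\varphi\|_w^2\lesssim\eta+C_\eta\,\varepsilon^{-2}|\mathcal B|.\tag{3.8}$$
*In particular $\iint S\lesssim1$.*

*Proof.* Coercivity and (3.2) give
$$\|\varphi-\Pi\varphi\|_w\lesssim\varepsilon J+\varepsilon\|\varphi\|\,(\|\varphi\|+\|\varphi-\Pi\varphi\|_w).$$
Outside $\mathcal B$ the last term is absorbed. Together with (3.3) for $y=\Pi\varphi$, this proves (3.6).

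The first bound in (3.7) follows outside $\mathcal B$. On $\mathcal B$ it holds because $|g|\lesssim1/\varepsilon$. The second follows from $\|g\|\lesssim m$ and $g^2\lesssim(\Pi g)^2+|g-\Pi g|/\varepsilon$.

Finally, Young's inequality $yz\le H(z)+e^y$ with $y=w/\eta$ gives $\varepsilon^2\|\varphi\|_w^2\lesssim\langle w(G+1)\rangle\le\eta\langle H(G)\rangle+C_\eta$. This proves (3.8). ∎

### 3.2. Control by one ball of velocities

The next lemma assumes no uniform bound on mass, energy or entropy. Its first step uses the spreading geometry familiar from lower bounds for the Boltzmann equation [19].

**Lemma 6.** *Let $0\le G_j\in L^1(M)$. Assume that $G_j\to1$ in measure on some ball, and that $d_j:=\sqrt{G_j'G'_{j*}}-\sqrt{G_jG_{j*}}\to0$ in $L^2(\mu)$. Then $G_j\to1$ in $L^1(M)$.*

*Proof. Step 1: convergence in measure.* Pass to a subsequence such that $G_j\to1$ a.e. on a ball $B(v_0,\rho)$ and $d_j\to0$ $\mu$-a.e. Let $|v-v_0|<\sqrt2\rho$. If $v_*=v_0$ and $e\perp v-v_0$, then $v_*,v',v'_*\in B(v_0,\rho)$. This remains true on an open set of pairs $(v_*,e)$. Hence $G_j(v)\to1$ for almost every such $v$. By iteration, $G_j\to1$ in measure on every ball.

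*Step 2: bounded velocities.* Let $\mathcal S_j=\{1/2\le G_j\le2\}$ and fix $\rho$. For $|v|\le\rho$, consider the collisions with $|v_*-v|\le1$, weighted by $|v-v_*|\,dv_*de$. The laws of $v_*-v$, $v'-v$ and $v'_*-v$ are absolutely continuous and independent of $v$. So for large $j$, uniformly in $v$, at least half of these collisions have $v_*,v',v'_*\in\mathcal S_j$. For those, $G_j(v)\ge32$ implies $d_j^2\ge G_j(v)/8$. Thus
$$\langle G_j1_{|v|\le\rho}1_{G_j\ge32}\rangle\le C_\rho\|d_j\|_{L^2(\mu)}^2\to0,$$
and $G_j\to1$ in $L^1$ on every ball.

*Step 3: large velocities.* Let $N(r)=\langle G_j1_{|v|\le r}\rangle$. For large $r$, consider the set $Z$ of collisions with
$$r<|v|\le\tfrac65r,\qquad v_*\in\mathcal S_j\cap B(0,1),\qquad|v'|,|v'_*|\le r.$$
Since $6/5<\sqrt2$, the last condition holds for a fixed proportion of the directions $e$. So, for large $j$ and uniformly in $r$,
$$\int_ZG_jG_{j*}\,d\mu\gtrsim r\big(N(\tfrac65r)-N(r)\big).$$
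Now exchange the pre- and post-collisional variables. Given $(v',v'_*)$, the velocity $v_*$ is uniformly distributed on a sphere of diameter $|v'-v'_*|$. On $Z$ this diameter lies in $[r-1,2r]$, so a proportion $O(r^{-2})$ of the sphere lies in $B(0,1)$. Therefore
$$\int_ZG_j'G'_{j*}\,d\mu\lesssim r^{-1}N(r)^2.$$
As $G_jG_{j*}\le2G_j'G'_{j*}+2d_j^2$, we get
$$N(\tfrac65r)-N(r)\lesssim r^{-2}N(r)^2+r^{-1}\|d_j\|^2_{L^2(\mu)}.$$
Fix $\rho$ large. For large $j$, Step 2 gives $N(\rho)\le2$. Induction over the radii $(6/5)^i\rho$ shows that $N\le3$, and that $N(\infty)-N(\rho)\lesssim\rho^{-2}+\|d_j\|_{L^2(\mu)}^2$. Let $j\to\infty$, then $\rho\to\infty$. ∎

**Proposition 7.** *For almost every $(t,x)$,*
$$m^2\lesssim\int_{\mathsf B}g^2\,dv+\varepsilon^2J^2.$$

*Proof.* Norms on $\ker L$ are equivalent. So outside $\mathcal B$, (3.6) gives $\|\varphi\|\lesssim\|g\|_{L^2(\mathsf B)}+\varepsilon J+\eta_0\|\varphi\|$. We fix $\eta_0$ small enough to absorb the last term.

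On $\mathcal B$ it suffices to bound $\int_{\mathsf B}\beta(G-1)^2+\varepsilon^4J^2$ from below. This quantity depends only on the function $G(t,x,\cdot)$, which satisfies $\|\sqrt G-1\|>\eta_0/2$. If there were no positive lower bound, Lemma 6 would be contradicted. ∎

### 3.3. Layer estimates and compactness

**Proposition 8.** *For $\varepsilon\le s\le1/4$,*
$$\int_0^T\!\!\int_{\Lambda_s}m^2\lesssim s,\qquad\int_0^T\!\!\int_{\Lambda_s}\Big(\frac{\|g-\Pi g\|}\varepsilon+\langle w^k1_R|\mathcal Tg|\rangle\Big)\lesssim\sqrt s.\tag{3.9}$$

*Proof.* Let $Y=\int_0^Tg^2\,dt$. Then $v\cdot\nabla Y=2\int_0^Tg\mathcal Tg\,dt-\varepsilon[g^2]_0^T$. By (3.1) and (3.5), both $Y$ and $v\cdot\nabla Y$ are bounded in $L^1(\Omega^\varepsilon\times\mathsf B)$.

On the portion of a ray lying in $\Lambda_{1/4}$, the supremum of $Y$ is bounded by a constant times the integral of $Y+|v\cdot\nabla Y|$. So (R1) gives $\int_{\Lambda_s}\int_{\mathsf B}Y\lesssim s$. Proposition 7 now yields the first bound. The second follows from (3.5), (3.7) and $\int_0^T\!\int_{\Lambda_s}J\lesssim\sqrt s$. ∎

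Write $\Pi g=U\cdot b$, with $U=(\rho^\varepsilon,u^\varepsilon,\theta^\varepsilon)$. Note that $|U|\lesssim m$.

**Proposition 9.** *As $\varepsilon\to0$:*

*(a) $\lim_{N\to\infty}\limsup_\varepsilon\iint m^2\,1_{m>N}=0$, and $\iint_{\mathcal B}\|\varphi\|_w^2\to0$;*

*(b) $\iint\big(\|\varphi-\Pi\varphi\|_w^2+\|g-\Pi\varphi\|^2\big)\to0$;*

*(c) $\iint\big(\langle w\varphi^21_{\mathcal X}\rangle+\varepsilon^{-2}\langle w^k1_{\mathcal X}\rangle\big)\to0$;*

*(d) $\lim_{y\to0}\limsup_\varepsilon\|U(t,x+y)-U(t,x)\|_{L^2_{t,x}}=0$.*

*Proof.* (a) We adapt the mixing argument of [10]. Take $x_3<2/3$, $v\in\mathsf B$ and $s\le1/8$. Integrating along the ray, and using (3.5),
$$g^2(t,x,v)=g^2(t+\varepsilon s,x+sv,v)+O_{L^1}(s).$$
Let $\eta>0$. Where $\varepsilon m>\eta$, we have $g^2\lesssim\eta^{-2}m^2$. Elsewhere, (3.7) gives $\|g-\Pi g\|^2\lesssim\varepsilon^2J^2+\eta^2m^2$. So on $\mathsf B$ we have $g^2\le C_\eta m^2+O_{L^1}(\varepsilon^2+\eta^2)$.

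By (3.1), $\int_{\mathsf B}m^2(t+\varepsilon s,x+sv)\,dv\lesssim s^{-3}$. Proposition 7 then gives
$$m^2\le C_\eta s^{-3}+O_{L^1}(s+\eta^2+\varepsilon^2).$$
This proves the first claim. It implies $\varepsilon^{-2}|\mathcal B|\to0$, and the second claim follows from (3.8).

(b) Use (3.6) and (a), which gives $\iint(\varepsilon m)^2m^2\to0$.

(c) Since $\langle1_{\mathcal X}\rangle\lesssim\varepsilon^2m^2$, we have
$$\langle w\varphi^21_{\mathcal X}\rangle\lesssim\|\varphi-\Pi\varphi\|_w^2+\varepsilon m\|\varphi\|^2,$$
which tends to zero in $L^1$ by (a) and (b). Next,
$$\varepsilon^{-2}\langle w^k1_{\mathcal X}\rangle\lesssim\langle\varphi^21_{\mathcal X}\rangle^{1/2}\langle w^{2k}g^2\rangle^{1/2},$$
and (3.7) applies.

(d) We have $U=\int\zeta\,\Pi g\,dv$. Replace $\Pi g$ by $g$, follow the ray, and replace $g$ by $\Pi g$ again. By (3.5) and (3.7), in the region $x_3<2/3$,
$$U(t,x)=\mathcal A_sU(t+\varepsilon s,x)+O_{L^1}(s+\varepsilon).$$
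The gradient of $\mathcal A_sU$ is $O(1/s)$ in $L^2$. This gives equicontinuity in $L^1$ on compact subsets of $\Omega$. Part (a) upgrades it to $L^2$, up to the walls. ∎

## 4. Boundary layer analysis

Fix $t\le T$, and set $\Phi=\int_0^tg\,dt'$ and $V=\int_0^tU\,dt'$. All estimates below are uniform in $t$. We have $\|V\|_{L^1}\lesssim1$. Since $v\cdot\nabla\Phi=\int_0^t\mathcal Tg\,dt'-\varepsilon[g]_0^t$, Proposition 8 gives
$$\int_{\Lambda_s}\Big(\frac{\|\Phi-V\cdot b\|}\varepsilon+\langle w^k1_R|v\cdot\nabla\Phi|\rangle\Big)\lesssim\sqrt s,\qquad\varepsilon\le s\le1/4.\tag{4.1}$$

**Proposition 10 (kinetic trace theorem).** *There is $\bar V=(\bar\rho,\bar u,\bar\theta)$, bounded in $L^1(\mathbb T^2)$, such that*
$$\|\bar V(\cdot+y)-\bar V\|_{L^1}\lesssim\sqrt{\varepsilon+|y|},\tag{4.2}$$
$$\int_{\Lambda_s}|V(x)-\bar V(x_h)|\,dx\lesssim s^{3/2}\qquad(\varepsilon\le s\le1/4),\tag{4.3}$$
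$$\int_{\mathbb T^2}\big\langle1_{\mathcal C}1_R\,w|v_3|\,|\Phi(a,h(a),v)-\bar V(a)\cdot b|\big\rangle\,da\lesssim\sqrt\varepsilon.\tag{4.4}$$

*Proof. Step 1: decay of the oscillation.* We use a Campanato iteration. Let $Q_s(a)=\{x\in\Lambda_s:|x_h-a|<s\}$, and let $V_s(a)$ be the mean of $V$ on $Q_s(a)$. Put
$$\operatorname{osc}(s)=\int_{\mathbb T^2}\frac1{|Q_s(a)|}\int_{Q_s(a)}|V-V_s(a)|\,dx\,da.$$
Let $\varepsilon\le s\le1/16$. Arguing as in Proposition 9(d), now with (4.1), we find
$$\int_{\Lambda_s}|V-\mathcal A_sV|\lesssim s^{3/2}.$$

Let $0<\tau<1$ and $x,\tilde x\in Q_{\tau s}(a)$. The difference of the kernels of $\mathcal A_s$ at $x$ and at $\tilde x$ has mean zero, is $O(\tau s^{-3})$, and is supported in $Q_{4s}(a)$. So $|\mathcal A_sV(x)-\mathcal A_sV(\tilde x)|$ is at most $C\tau$ times the mean of $|V-V_{4s}(a)|$ on $Q_{4s}(a)$. Consequently
$$\operatorname{osc}(\tau s)\le C\tau^{-1}\sqrt s+C\tau\operatorname{osc}(4s).$$
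Fix $\tau$ with $C\tau\le\frac12\sqrt{\tau/4}$. Then $o(s)=\operatorname{osc}(s)/\sqrt s$ satisfies $o(\tau s)\le C_\tau+\frac12o(4s)$. It is bounded for $s$ of order one. Hence $\operatorname{osc}(s)\lesssim\sqrt s$ for $\varepsilon\le s\le1/4$.

*Step 2: definition of $\bar V$.* If $s\le s'\le2s$ and $|y|\le s$, inclusion of the boxes gives
$$\|V_s-V_{s'}\|_{L^1}+\|V_s(\cdot+y)-V_s\|_{L^1}\lesssim\operatorname{osc}(2s).$$
Set $\bar V=V_\varepsilon$. Summing over dyadic scales, we obtain
$$\|\bar V-V_s\|_{L^1}\lesssim\sqrt s.\tag{4.5}$$
Taking $s=\varepsilon+|y|$ gives (4.2). For (4.3), insert $V_s(a)$ and average over $|a-x_h|<s$.

*Step 3: the trace.* Let $v\in\mathcal C$, $|v|\le R$, and $x_s=(a,h(a))+\operatorname{sign}(v_3)\,sv$ for $0<s<\varepsilon$. Compare $\Phi(x_0,v)$ successively with
$$\Phi(x_s,v),\qquad V(x_s)\cdot b,\qquad\bar V((x_s)_h)\cdot b,\qquad\bar V(a)\cdot b.$$
Average in $s$, integrate in $a$, and use (R1), (4.2) and (4.3). This gives
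$$|v_3|\int_{\mathbb T^2}|\Phi(x_0,v)-\bar V(a)\cdot b|\,da\lesssim\int_{\Lambda_{2\varepsilon w}}\Big(|v\cdot\nabla\Phi|+\frac{|\Phi-V\cdot b|}\varepsilon\Big)dx+w^4\sqrt\varepsilon.$$
Now integrate against $wM\,dv$ over the shell $2^j\le w<2^{j+1}$. By (4.1) with $k=2$, the first term on the right contributes $O(2^{-j}\sqrt{2^j\varepsilon})$. The sum over $j$ is $O(\sqrt\varepsilon)$. ∎

The reflection law has not been used so far. It enters now.

**Corollary 11.** *Under (H), $\ \|\bar u\|_{L^1(\mathbb T^2)}\lesssim\sqrt{\delta+\varepsilon}/\sigma$.*

*Proof.* Let $v^\sharp=v-2(v\cdot n)n$. At the wall, $\Phi(v)=\Phi(v^\sharp)$, whereas
$$\bar V\cdot b(v)-\bar V\cdot b(v^\sharp)=2(v\cdot n)(\bar u\cdot n).$$
Integrate over the ball of (R2) centred at $n$, and use (4.4). We get $\int_E|\bar u\cdot n|\lesssim\sqrt\varepsilon$.

Now apply (H) with $\xi=\bar u(a)$ on the square centred at $a$, and integrate in $a$:
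$$\sigma\|\bar u\|_{L^1}\le\int_E|\bar u\cdot n|+\sup_{|y|\le\delta}\|\bar u(\cdot+y)-\bar u\|_{L^1}\lesssim\sqrt{\delta+\varepsilon}.\qquad∎$$

## 5. The no-slip condition

We now prove Theorem 1. Steps 1 to 4 use neither (H) nor (H′), and will serve again in Section 6.

**Step 1: the limit and its trace.** Extract a subsequence such that $\varphi$, $\varphi(0)$ and $q$ converge weakly in $L^2$, to $g^0$, $g^{in}$ and $q^0$. The functions $(G-1)/\varepsilon$ and $g$ differ from $\varphi$ by $O(\varepsilon\varphi^2)$, so they have the same limits. By Proposition 9(b), $g^0=(\rho,u,\theta)\cdot b$.

The last bound in (3.5) gives $\langle\psi\,v\cdot\nabla g^0\rangle=\langle\!\langle\psi q^0\rangle\!\rangle$ in $\Omega$. By density, this holds whenever $\|\psi\|_w<\infty$. The symmetries of $q$ give $\langle\!\langle\psi q^0\rangle\!\rangle=-\frac14\langle\!\langle q^0\,\Sigma\psi\rangle\!\rangle$.

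Taking $\psi=1$ and $\psi=v$, we find $\operatorname{div}u=0$ and $\nabla(\rho+\theta)=0$. Hence $v\cdot\nabla g^0=A:D(u)+B\cdot\nabla\theta$. By isotropy,
$$\langle\!\langle\hat Aq^0\rangle\!\rangle=2\nu D(u),\qquad\langle\!\langle\hat Bq^0\rangle\!\rangle=\tfrac52\kappa\nabla\theta=\tfrac52\kappa\nabla\vartheta.\tag{5.1}$$
By Korn's inequality, $\rho,u,\theta\in L^2(0,T;H^1(\Omega))$.

The choice $\psi=L^{-1}(v\cdot\nabla g^0)$ and the Cauchy–Schwarz inequality give
$$\tfrac14\langle\!\langle(q^0)^2\rangle\!\rangle\ge2\nu|D(u)|^2+\tfrac52\kappa|\nabla\vartheta|^2.$$
Also $\frac12\|g^0\|^2\ge\frac12|u|^2+\frac54\vartheta^2$, and $H(z)\sim2(\sqrt z-1)^2$ as $z\to1$. So (1.2) follows from (1.1) by lower semicontinuity, as in [3].

For fixed $s$, the averages $V_s$ converge in $L^1(\mathbb T^2)$ to the corresponding averages of $\int_0^t(\rho,u,\theta)$. Letting $s\to0$ in (4.5), we obtain
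$$\bar V\to\int_0^t(\rho,u,\theta)\big|_{x_3=0}\,dt'\quad\text{in }L^1(\mathbb T^2).\tag{5.2}$$

**Step 2: conservation defects.** In the rest of this section we replace $g$ by $1_Rg$. This changes every moment by $O(\varepsilon^N)$ for all $N$, uniformly in $(t,x)$. For $P\in\{1,v_j,|v|^2\}$,
$$\partial_t\langle Pg\rangle+\varepsilon^{-1}\operatorname{div}\langle vPg\rangle=\mathcal D_P:=\varepsilon^{-3}\langle\!\langle P\,1_R\,\beta'(G-1)\,(G'G'_*-GG_*)\rangle\!\rangle.$$
Let $\mathcal N$ be the set of collisions with $|v|^2+|v_*|^2\le R^2$ and with none of the four velocities in $\mathcal X$. It is invariant under the collision symmetries, and $1_R\beta'(G-1)=1$ on it. So $\mathcal N$ contributes zero.

On the complement, we expand as in (3.4) and use $\sqrt{G_*}\lesssim1+\varepsilon|\varphi_*|1_{\mathcal X}(v_*)$. This gives
$$|\mathcal D_P|\lesssim J\big(\varepsilon^{-2}\langle w^51_{\mathcal X}\rangle+\langle w\varphi^21_{\mathcal X}\rangle+\varepsilon\big)^{1/2}+\varepsilon R^2J^2.$$
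By Proposition 9(c), $\mathcal D_P\to0$ in $L^1((0,T)\times\Omega^\varepsilon)$.

Put $\pi^\varepsilon=\rho^\varepsilon+\theta^\varepsilon$, $\vartheta^\varepsilon=\theta^\varepsilon-\frac25\pi^\varepsilon$, $F_A=\varepsilon^{-1}\langle Ag\rangle$ and $F_B=\varepsilon^{-1}\langle Bg\rangle$. With errors $o(1)$ in $L^1$, we have shown that
$$
\begin{aligned}
&\partial_tu^\varepsilon+\varepsilon^{-1}\nabla\pi^\varepsilon+\operatorname{div}F_A=o(1),\\
&\partial_t\vartheta^\varepsilon+\tfrac25\operatorname{div}F_B=o(1),\\
&\partial_t\pi^\varepsilon+\tfrac53\varepsilon^{-1}\operatorname{div}u^\varepsilon+\tfrac23\operatorname{div}F_B=o(1).
\end{aligned}\tag{5.3}
$$
By specular reflection, no boundary term appears when the last two equations are tested against smooth functions. The same holds for the first equation and fields tangent to $\partial\Omega^\varepsilon$.

**Step 3: fluxes.** By (3.7), $F_A$ and $F_B$ are bounded in $L^1$. Let $Z$ be $A$ or $B$, and $P=\Pi\varphi$. We first claim that
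$$\varepsilon^{-1}\langle Z(g-\varphi)\rangle=\tfrac14\langle ZP^2\rangle+o_{L^1}(1).$$
Velocities $|v|>R$ are negligible. The set $\mathcal X$ contributes at most
$$C\langle\varphi^21_{\mathcal X}\rangle^{1/2}\big(\varepsilon^{-2}\langle|Z|^21_{\mathcal X}\rangle\big)^{1/2}+C\varepsilon m\|\varphi\|^2.$$
Outside $\mathcal X$ we have $g-\varphi=\varepsilon\varphi^2/4$, and replacing $\varphi^2$ by $P^2$ costs at most $C\|\varphi-P\|(\langle|Z|^2g^2\rangle^{1/2}+\|\varphi\|)$. These errors vanish in $L^1$, by (3.7) and Proposition 9.

Next, (3.2) gives
$$\varepsilon^{-1}\langle Z\varphi\rangle=-\langle\!\langle\hat Zq\rangle\!\rangle+\tfrac12\langle\!\langle\hat Z(\varphi'\varphi'_*-\varphi\varphi_*)\rangle\!\rangle.$$
By Proposition 9(b), we may replace $\varphi$ by $P$ in the last term. Since $P'P'_*-PP_*=-\frac12\Sigma(P^2)$, that term becomes $\frac14\langle ZP^2\rangle$. Computing the Gaussian moments, we obtain in $L^1$
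$$F_A=u^\varepsilon\otimes u^\varepsilon-\tfrac13|u^\varepsilon|^2I-\langle\!\langle\hat Aq\rangle\!\rangle+o(1),\qquad F_B=\tfrac52u^\varepsilon\theta^\varepsilon-\langle\!\langle\hat Bq\rangle\!\rangle+o(1).\tag{5.4}$$

**Step 4: acoustic waves.** Let $\mathbb T=\mathbb T^2\times(\mathbb R/2\mathbb Z)$. Call a function on $\mathbb T$ *symmetric* if it is even in $x_3$. Call a field $X$ symmetric if $X_h$ is even and $X_3$ is odd.

Put $r=2\|h\|_\infty+\sqrt\varepsilon$. Let $\eta_r(x_3)$ be a cut-off supported in $(r,1-r)$ and equal to $1$ on $(2r,1-2r)$, with $|\eta_r'|\lesssim1/r$. Add to each of $\eta_ru^\varepsilon$ and $\pi^\varepsilon$ its mirror image in $\{x_3=0\}$, and periodize in $x_3$. This defines symmetric $\tilde u$ and $\tilde\pi$ on $\mathbb T$. By Proposition 9(a), they are $o(1)$-close in $L^2_{t,x}$ to the symmetric extensions of $u^\varepsilon|_\Omega$ and $\pi^\varepsilon|_\Omega$.

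Test the first and third equations of (5.3) against $\varepsilon\eta_rX$ and $\varepsilon\chi$, with $X$ and $\chi$ smooth and symmetric. The function $\operatorname{div}(\eta_rX)-\operatorname{div}X$ is bounded and is supported within $O(r)$ of the walls. Hence
$$\varepsilon\partial_t\tilde u+\nabla\tilde\pi\to0,\qquad\varepsilon\partial_t\tilde\pi+\tfrac53\operatorname{div}\tilde u\to0\qquad\text{in }L^1(0,T;C^1(\mathbb T)').$$
In the limit, $\operatorname{div}u=0$ on $\mathbb T$. Thus $u_3=0$ on $\partial\Omega$.

Let $u_\varrho$ and $\pi_\varrho$ be the convolutions of $\tilde u$ and $\tilde\pi$ with a radial mollifier $\varrho$. They are bounded together with their space derivatives. As in [15],
$$\operatorname{div}(u_\varrho\otimes u_\varrho)=\operatorname{curl}u_\varrho\times u_\varrho+\nabla\big(\tfrac12|u_\varrho|^2-\tfrac3{10}\pi_\varrho^2\big)-\tfrac35\varepsilon\partial_t(\pi_\varrho u_\varrho)+o(1),\tag{5.5}$$
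$$\operatorname{div}(\pi_\varrho u_\varrho)=-\varepsilon\partial_t\big(\tfrac12|u_\varrho|^2+\tfrac3{10}\pi_\varrho^2\big)+o(1).\tag{5.6}$$
By Proposition 9(d), the mollification error is small in $L^2$, uniformly as $\varepsilon\to0$.

For smooth $\chi$, the function $\int\vartheta^\varepsilon\chi$ is bounded in $W^{1,1}(0,T)$. With Proposition 9(d), this gives $\vartheta^\varepsilon\to\vartheta$ strongly in $L^2$. By (5.6), $\pi^\varepsilon u^\varepsilon$ tends weakly to zero against gradients of smooth symmetric functions. These functions are dense in $H^1(\Omega)$. So (5.1), (5.3) and (5.4) yield the equation for $\vartheta$, with its initial datum and the Neumann condition.

For the velocity, let $\mathcal V$ be one of two classes of smooth divergence-free fields: those with compact support in $\Omega$, or all the symmetric ones. Consider the property

**(C)** *For each $X\in\mathcal V$, the function $t\mapsto\int u^\varepsilon\cdot X$ is the sum of a function bounded in $W^{1,1}(0,T)$ and a function tending uniformly to zero.*

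Fix $X\in\mathcal V$, and let $\varrho$ have small support. For $x\in\operatorname{supp}X$, each component of $\operatorname{curl}u_\varrho(t,x)$ is the pairing of $\tilde u$ with a field of $\mathcal V$. So under (C), $\operatorname{curl}u_\varrho$ converges strongly in $L^2((0,T)\times\operatorname{supp}X)$. We pass to the limit in (5.5), and then remove the mollification. With (5.1) and (5.4), we find that (C) implies
$$\int_0^t\!\!\int F_A:\nabla X\to\int_0^t\!\!\int_\Omega\big(u\otimes u-2\nu D(u)\big):\nabla X\qquad\text{for all }X\in\mathcal V.\tag{5.7}$$

**Step 5: conclusion.** For compactly supported fields, (C) follows from (5.3). Then (5.7) gives the Navier–Stokes equation and its initial datum.

Under the assumptions of Theorem 1, Corollary 11 and (5.2) show that $\int_0^tu|_{x_3=0}\,dt'=0$ for every $t$. This is the no-slip condition.

Finally, $|\varepsilon^{-1}\langle vG\rangle-u^\varepsilon|\lesssim\varepsilon\|\varphi\|_w^2$, up to the negligible effect of $1_R$, and the right side is $O(\varepsilon)$ in $L^1$. So (1.3) follows from (4.3) and Corollary 11. ∎

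## 6. The slip conditions

In this section $\mathcal V$ is the class of all smooth symmetric divergence-free fields. It is dense in $\{X\in H^1(\Omega):\operatorname{div}X=0,\ X_3|_{\partial\Omega}=0\}$. We must verify (C) and compute the force exerted by the wall. Only the contribution of the lower wall is written.

### 6.1. Proof of Theorem 2

After extraction, either $\delta\ge\varepsilon$ throughout or $\delta\le\varepsilon$ throughout. In both cases $\sigma\to0$. Fix $X\in\mathcal V$.

**Case $\delta\ge\varepsilon$.** Let $\eta\in C_c^\infty(-1,1)$ equal $1$ near $0$. Put $\mathsf h(x)=h(x_h)\eta(x_3/\delta)$ and $y=(x_h,x_3-\mathsf h(x))$. Define the Piola transform
$$X^\varepsilon_h=(1-\partial_3\mathsf h)X_h(y),\qquad X^\varepsilon_3=X_3(y)+\nabla_h\mathsf h\cdot X_h(y).\tag{6.1}$$
This field is divergence-free and tangent to $\Gamma$. The difference $X^\varepsilon-X$ is supported in $\Lambda_{2\delta}$, and satisfies $|X^\varepsilon-X|\lesssim\sigma$ and $|\nabla(X^\varepsilon-X)|\lesssim\sigma/\delta$.

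Testing (5.3) against $X^\varepsilon$, we get, uniformly in $t$,
$$\Big[\int u^\varepsilon\cdot X\Big]_0^t=\int_0^t\!\!\int F_A:\nabla X+\mathcal F^\varepsilon(t)+o(1),\tag{6.2}$$
where $\mathcal F^\varepsilon(t)=\int_0^t\!\int F_A:\nabla(X^\varepsilon-X)$. By (3.9),
$$\|\mathcal F^\varepsilon\|_{W^{1,1}(0,T)}\lesssim\sigma/\sqrt\delta\to0.\tag{6.3}$$

**Case $\delta\le\varepsilon$.** Here $\sigma^2\ll\varepsilon$. We test against $X$ itself. By Green's formula and specular reflection, (6.2) holds with
$$\mathcal F^\varepsilon(t)=\frac1\varepsilon\int_\Gamma(X\cdot n)\,\mathsf p\,dS,\qquad\mathsf p=\langle1_R(v\cdot n)^2\Phi\rangle.$$
We claim that $\|\mathsf p-\bar p\|_{L^1}\lesssim\sqrt\varepsilon$, where $\bar p=\bar\rho+\bar\theta=\langle(v\cdot n)^2\,\bar V\cdot b\rangle$.

On $\mathcal C$ we have $(v\cdot n)^2\lesssim w|v_3|$, and (4.4) applies. Outside $\mathcal C$ we have $|v_3|+|v\cdot n|\lesssim\sigma w$ and $|\Phi|\lesssim1/\varepsilon$. These velocities contribute $O(\sigma^3/\varepsilon)$, which is $O(\sqrt\varepsilon)$. This proves the claim.

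Now $(X\cdot n)\,dS=(-X_h(a,0)\cdot\nabla h+O(\sigma\delta))\,da$. Let $f=\bar p\,X_h(\cdot,0)$, and let $f_\varepsilon$ be its mollification at scale $\varepsilon$. By (4.2), $\|f-f_\varepsilon\|_{L^1}+\varepsilon\|\nabla f_\varepsilon\|_{L^1}\lesssim\sqrt\varepsilon$. So
$$\Big|\int f\cdot\nabla h\Big|\le\Big|\int(f-f_\varepsilon)\cdot\nabla h\Big|+\Big|\int h\operatorname{div}f_\varepsilon\Big|\lesssim\sigma\sqrt\varepsilon.$$
Hence $\sup_t|\mathcal F^\varepsilon|\lesssim\sigma/\sqrt\varepsilon\to0$.

In both cases (6.2) implies (C). By (5.7), the limit of (6.2) is the weak formulation of the perfect slip problem. ∎

### 6.2. Proof of Theorem 3

We first check that the friction coefficient is well defined.

**Lemma 12.** *Let $k\ne0$ and $\xi=(k,\ell)$. Then $i\xi\cdot v+L$ is invertible from the domain of $L$ onto $L^2(M)$. Set $f_\xi=(i\xi\cdot v+L)^{-1}v_3^2$ and $\alpha(\xi)=\langle v_3^2f_\xi\rangle$. Then $\alpha>0$ and $\int_{\mathbb R}(\alpha+\|f_\xi\|^2)\,d\ell<\infty$.*

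*Proof.* The operator is a compact perturbation of multiplication by $\lambda+i\xi\cdot v$. An element of its null space lies in $\ker L$, by coercivity, and is then annihilated by $\xi\cdot v$. So the operator is invertible.

Write $f=f_\xi$. Since $\overline{f(v)}=f(-v)$, the number $\alpha$ is real. Hence $\alpha=\langle\bar fLf\rangle\gtrsim\|f-\Pi f\|_w^2$. If $\alpha=0$, then $f$ is a polynomial and $i(\xi\cdot v)f=v_3^2$, which is impossible for $k\neq0$.

Pairing the equation with $(\xi\cdot v)\overline{\Pi f}$ gives $\|f\|\le C_k(|\xi|^{-1}+\sqrt\alpha)$. Finally, $f=(v_3^2+\mathcal Kf)/(\lambda+i\xi\cdot v)$. Therefore
$$\alpha\le\alpha_0+C\sqrt{\alpha_0}\,\|f\|,\qquad\alpha_0=\Big\langle\frac{\lambda v_3^4}{\lambda^2+(\xi\cdot v)^2}\Big\rangle.$$
It follows that $\alpha\le C_k(\alpha_0+|\xi|^{-2})$. To conclude, note that $\int\alpha_0\,d\ell=\pi\langle|v_3|^3\rangle$. ∎

Use (6.1) with $\delta=\varepsilon$ and $\sigma=\sqrt\varepsilon$. The bound in (6.3) is now $O(1)$, so (C) and (5.7) hold. Fix $t$ and put $u^t=\int_0^tu_h|_{x_3=0}\,dt'$. It remains to prove that
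$$\mathcal F^\varepsilon(t)\to-\int_{\mathbb T^2}\mathbf Au^t\cdot X_h(\cdot,0).\tag{6.4}$$

**Step 1: linearization.** For bounded $\psi(v)$ with bounded support,
$$|\langle g\,L\psi\rangle+\varepsilon\langle\psi\,\mathcal Tg\rangle|\lesssim\varepsilon m^2+\varepsilon^2S.\tag{6.5}$$
Indeed, by (3.5) we may replace $\langle\psi\mathcal Tg\rangle$ by $\langle\!\langle\psi q\rangle\!\rangle$. On $\mathcal B$, both terms are then $O(\varepsilon^{-1}+\varepsilon J)$, which suffices.

Outside $\mathcal B$, use (3.2), $|g-\varphi|\lesssim\varepsilon\varphi^2$ and $|L\psi|\lesssim w$. The error is $O(\varepsilon\|\varphi\|_w^2)$, and $\|\varphi\|_w^2\lesssim m^2+\varepsilon^2J^2$ by (3.6). This proves (6.5).

By (3.9), the integral of (6.5) over $(0,t)\times\Lambda_{C\varepsilon}$ is $O(\varepsilon^2)$.

**Step 2: the boundary layer profile.** Fix a frequency $k$ of $\omega$ and $\chi\in C^\infty(\mathbb T^2)$. Set
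$$\Psi^\varepsilon(z,v)=\varepsilon^{-1/2}\int_{\mathbb T^2}\chi(a)e^{-ik\cdot a/\varepsilon}\,\Phi(a,h(a)+\varepsilon z,v)\,da.$$
Shifting $a$ by half a period and using (4.2), we find $\int\chi e^{-ik\cdot a/\varepsilon}\bar V\,da=O(\sqrt\varepsilon)$. With (4.1) and (4.3), this gives
$$\int_0^N\|\Psi^\varepsilon\|\,dz\lesssim N^{3/2},\qquad1\le N\le1/(4\varepsilon).$$
So a subsequence converges weakly to a measure $\Psi$ on $[0,\infty)$, with values in $L^2(M)$ and polynomial growth.

Let $\psi\in C_c^\infty([0,\infty)\times\mathbb R^3)$, with $\psi(0,\cdot)$ even in $v_3$. We claim that
$$\int_{[0,\infty)}\langle\Psi\,\mathcal L^*\psi\rangle=c\,\langle v_3^2\psi(0,\cdot)\rangle,\tag{6.6}$$
where
$$\mathcal L^*=-v_3\partial_z+ik\cdot v_h+L,\qquad c=i\omega_k\int\chi\,k\cdot u^t.$$

Let $O(x_h)$ be the rotation of smallest angle that takes $(0,0,1)$ to $n$. Then $|O-I|+\varepsilon|\nabla O|\lesssim\sqrt\varepsilon$. The test function
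$$Y(x,v)=\chi(x_h)e^{-ik\cdot x_h/\varepsilon}\,\psi(d(x)/\varepsilon,O^{T}v)$$
satisfies the reflection law on $\Gamma$ exactly. Moreover
$$(-\varepsilon v\cdot\nabla+L)Y=\chi e^{-ik\cdot x_h/\varepsilon}(\mathcal L^*\psi)(d/\varepsilon,v)+\sqrt\varepsilon\,r^\varepsilon,$$
where $\|r^\varepsilon\|\lesssim1$ and $r^\varepsilon$ is supported in $\Lambda_{C\varepsilon}$. Split
$$I(f)=\varepsilon^{-3/2}\int\langle f\,(-\varepsilon v\cdot\nabla+L)Y\rangle\,dx$$
accordingly as $I_1(f)+I_2(f)$. Then $I_1(\Phi)=\int\langle\Psi^\varepsilon\mathcal L^*\psi\rangle\,dz$. By Green's formula and Step 1, $I(\Phi)=O(\sqrt\varepsilon)$.

To compute $I_2$, take a fixed smooth $W=(W_0,\mathbf w,W_4):\mathbb T^2\to\mathbb R^5$, and $f=W\cdot b$. Since $k\ne0$, oscillation gives $I_1(f)\to0$. Since $Lf=0$, Green's formula gives
$$I(f)=\varepsilon^{-1/2}\langle v_3^2\psi(0,\cdot)\rangle\int\chi e^{-ik\cdot a/\varepsilon}\big(\mathbf w_3-\sqrt\varepsilon\,\mathbf w_h\cdot\nabla\omega(a/\varepsilon)\big)\,da+O(\sqrt\varepsilon).$$
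Hence
$$I_2(f)\to-i\omega_k\langle v_3^2\psi(0,\cdot)\rangle\int\chi\,k\cdot\mathbf w_h.$$
On the other hand, (4.1) and (4.3) give $|I_2(\Phi-f)|\lesssim\sqrt\varepsilon+\|\bar V-W\|_{L^1}$. Let $W$ approximate the limit in (5.2). This proves (6.6).

**Step 3: solving for the profile.** In (6.6), take $\psi=z\,\eta(z/r)\psi_1(v)$ and let $r\to0$. We find that $\Psi$ has no mass at $z=0$. Extend $\Psi$ so that it is invariant under $(z,v_3)\mapsto(-z,-v_3)$. Then (6.6) becomes
$$(v_3\partial_z+ik\cdot v_h+L)\Psi=2c\,v_3^2\,\delta_{z=0}.\tag{6.7}$$
By density, this holds against Schwartz functions of $z$ with values in the domain of $L$.

Take the Fourier transform in $z$. The inverse in Lemma 12 depends smoothly on $\ell$, so $\hat\Psi=2cf_\xi$. In particular $\Psi$ is unique and square integrable. The moment $\mathsf p(z)=\langle v_3^2\Psi\rangle$ is continuous, and
$$\mathsf p(0)=\frac1{2\pi}\int2c\,\alpha(k,\ell)\,d\ell=c\,\gamma(k).\tag{6.8}$$

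**Step 4: the force.** By (6.1), in $\Lambda_{2\varepsilon}$,
$$\nabla(X^\varepsilon-X)=\varepsilon^{-1/2}\,\nabla_{y,z}\mathsf W(x_h;x_h/\varepsilon,d/\varepsilon)+O(1),$$
where
$$\mathsf W(a;y,z)=\big(-\omega(y)\eta'(z)X_h(a,0),\ \eta(z)\nabla\omega(y)\cdot X_h(a,0)\big).$$
By (3.9), the $O(1)$ term contributes $O(\sqrt\varepsilon)$ to $\mathcal F^\varepsilon$. As $\mathsf W$ is divergence-free in $(y,z)$, we have $A:\nabla\mathsf W=v\cdot\nabla(\mathsf W\cdot v)$.

Write $\omega=\sum\overline{\omega_k}e^{-ik\cdot y}$. For $j=1,2$, let $\Psi_{k,j}$ be the profile associated with $\chi=X_j(\cdot,0)$. Then
$$\mathcal F^\varepsilon(t)\to-\sum_{k,j}\overline{\omega_k}\int_0^\infty\big\langle\Psi_{k,j}\,(v_3\partial_z-ik\cdot v_h)(\eta'v_j+ik_j\eta v_3)\big\rangle\,dz.$$
The function $\eta'v_j$ lies in $\ker L$ and vanishes near $z=0$. By (6.7), it contributes nothing.

The $v_3$-moment of (6.7) reads $\mathsf p'+ik\cdot\langle v_hv_3\Psi\rangle=0$. Therefore
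$$\int_0^\infty\langle\Psi\,(v_3\partial_z-ik\cdot v_h)(\eta v_3)\rangle\,dz=\int_0^\infty(\mathsf p\eta)'\,dz=-\mathsf p(0).$$
By (6.8), the limit of $\mathcal F^\varepsilon(t)$ is
$$\sum_{k,j}ik_j\overline{\omega_k}\,\gamma(k)\,i\omega_k\int X_j\,k\cdot u^t=-\sum_k\gamma(k)|\omega_k|^2\int(k\cdot X_h)(k\cdot u^t).$$
This is (6.4). With (5.7), the limit of (6.2) is the weak formulation of the Navier problem. ∎
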